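\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\bP}{\overline{\Phi}}
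\newcommand{\hn}{\widehat{\nabla}}

\begin{document}
\title{Equality in the Positive Mass Theorem with Charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the equality case of the Gibbons--Hull inequality $E^2\ge |P|^2+|Q|^2$ for nonzero charge. An asymptotically flat initial data set with weakly trapped boundary that satisfies the charged dominant energy condition and attains equality is a slice of a Majumdar--Papapetrou spacetime. In dimension three the Maxwell field is arbitrary. In higher dimensions we treat electric fields on spin manifolds. The same conclusion holds for every local minimizer of the mass-to-charge ratio. Earlier proofs required a maximal slice, a Killing vector assumed to be timelike, or a solution of a coupled Dirac--Jang system.
\end{abstract}

\maketitle

\section{Introduction}

The following theorem identifies the initial data sets that saturate the positive mass theorem with charge. Here \emph{admissible} means asymptotically flat, with compact and weakly trapped boundary (possibly empty), and satisfying the charged dominant energy condition. In dimensions $n\ge4$ it also means that the manifold is spin and the field is electric. Section~\ref{sec:prelim} contains the definitions.

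\begin{Theorem}\label{thm:main}
Let $n\ge3$, and let $(M,g,k,\F)$ be an admissible $n$-dimensional charged initial data set with $Q\neq0$ and $E^2=|P|^2+|Q|^2$. After $\F$ is multiplied by a constant of modulus one, the data on $\Int M$ are those of a spacelike graph over $\R^n\setminus\{p_1,\dots,p_\ell\}$ in a Majumdar--Papapetrou spacetime
\begin{equation}\label{eq:MP}
\mathbf g=-U^{-2}dt^2+U^{\frac2{n-2}}|dx|^2,\qquad \mathbf F=d(U^{-1})\wedge dt.
\end{equation}
The points $p_j$ correspond to the components of $\partial M$, and these are marginally trapped. The function $U>0$ tends to $1$ at infinity and satisfies
\[
-\Delta U=(n-2)\omega_{n-1}\sum_j m_j\delta_{p_j}+S,\qquad m_j>0,\quad S\ge0.
\]
Away from the $p_j$, the function $S$ is smooth and has the same zero set as each of the matter densities $\mu$ and $\rho$.
\end{Theorem}

Nothing is assumed about $\tr_gk$, about the topology of $M$, or about the number of boundary components. It is also enough for the data to be optimal among their neighbors.

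\begin{Definition}\label{def:min}
An admissible data set with $Q\ne0$ \emph{locally minimizes the mass-to-charge ratio} if it minimizes $(E^2-|P|^2)/|Q|^2$ among the admissible data sets with nonzero charge in some $C^2_{-q}\times C^1_{-1-q}\times C^1_{-1-q}$ neighborhood.
\end{Definition}

\begin{Theorem}\label{thm:min}
If an admissible data set locally minimizes the mass-to-charge ratio, then $E^2=|P|^2+|Q|^2$. Hence the conclusion of Theorem~\ref{thm:main} holds.
\end{Theorem}

Let us recall what was known. G.~Gibbons and C.~Hull \cite{GH} proved the inequality in dimension three by Witten's method. It was extended to black holes by Gibbons, S.~Hawking, G.~Horowitz and M.~Perry \cite{GHHP}, and R.~Bartnik and P.~Chru\'sciel \cite{BC} gave a full analytic treatment. S.~Raulot \cite{Ra} proved it for electric fields on spin manifolds of higher dimension. When $Q=0$, equality reads $E=|P|$, and that problem is the subject of \cite{BeC,HL,HZ,HiH}.

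In dimension three, equality produces a parallel spinor for a modified connection, and with it a causal Killing vector. K.~P.~Tod \cite{Tod} showed that where this vector is timelike, the metric is locally of Israel--Wilson--Perj\'es type. This class is much larger than \eqref{eq:MP}. J.~Hartle and Hawking \cite{HH} conjectured in 1972 that its only black holes are the Majumdar--Papapetrou ones. Chru\'sciel, H.~Reall and Tod \cite{CRT} proved this in electrovacuum under the hypothesis that the Killing vector is timelike away from the horizon, which yields rigidity for maximal data. M.~Khuri and G.~Weinstein \cite{KW} treated non-maximal data conditionally, assuming that a coupled Dirac--Jang system can be solved. In higher dimensions, J.~Lucietti \cite{Lu} classified the extremal black holes that are assumed to be static. We know of no unconditional result for general $k$ in any dimension.

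The timelike hypothesis cannot be removed by a local argument. In the Kerr--Newman metric with mass equal to charge and $a\ne0$, the Killing vector is causal, and it becomes null along a ring on which the metric is smooth. S.~Hirsch and L.-H.~Huang \cite{HiH} have a strong maximum principle that excludes such points, but it requires $\mathrm{Ric}(K,K)\le0$ for the Killing vector $K$, and a Maxwell field has the opposite sign.

For source-free fields, Theorem~\ref{thm:main} gives the statement of Hartle and Hawking at the level of initial data.

\begin{Corollary}\label{cor:main}
In Theorem~\ref{thm:main} or Theorem~\ref{thm:min}, suppose also that $\Div\F=0$. Then the data are electrovacuum, and $U=1+\sum_{j}m_j|x-p_j|^{2-n}$.
\end{Corollary}

The proof runs as follows. We regard the data as a constrained minimizer. Using a charged version of the modified constraint operator of J.~Corvino and Huang \cite{CH}, we obtain a Lagrange multiplier $Y=(N,X,\Lambda)$, which consists of a lapse, a shift and an electromagnetic potential. It is unique, it satisfies $N^2\ge|X|^2+|\Lambda|^2$, and $\Lambda$ vanishes on $\partial M$. The inequality, read at infinity, gives Theorem~\ref{thm:min}. Uniqueness gives $H^1(M;\R)=0$, and it shows that all spinors that saturate Witten's estimate have the same square $Y$. For $n\ge4$ this forces the data to be static. For $n=3$ the spinors define a map $M\to\R^3$ of degree one whose Jacobian is $N|\Lambda|^2$. A null ring would be a branch curve of this map, which the degree does not allow.

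The variational strategy is that of Huang and D.~Lee \cite{HL}, which builds on Bartnik \cite{Ba}; see also \cite{SW}. We replace their Lagrange multiplier theorem by separation of convex cones, so that the multiplier is automatically causal. Unlike \cite{HL}, we do not dispense with spinors, and magnetic fields and non-spin manifolds in dimensions $n\ge4$ are not covered. The closed one-forms of Section~\ref{sec:three} are those of \cite{Tod,CRT}, and Lemma~\ref{lem:phase} is a variant of an argument in \cite{CRT}. The use of a covering space in Corollary~\ref{cor:H1} is familiar from topological censorship \cite{EGP}.

Section~\ref{sec:prelim} sets up notation, and Section~\ref{sec:multiplier} constructs the multiplier. Sections~\ref{sec:three} and~\ref{sec:higher} analyze it for $n=3$ and $n\ge4$, and Section~\ref{sec:main} completes the proof. Two standard computations are placed in the appendices.

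\section{Preliminaries}\label{sec:prelim}

\begin{definition}
Let $n\ge3$ and $c=\frac{n-1}{n-2}$. A \emph{charged initial data set} is a connected oriented $n$-manifold $M$ with a smooth metric $g$, a smooth symmetric $2$-tensor $k$, and a smooth complex vector field $\F=\E+i\B$. If $n\ge4$, we require that $M$ be spin and that $\B=0$, and we omit all cross products. With $\pi=k-(\tr_gk)g$, the matter densities are
\[
\mu=\tfrac12\big(R_g+(\tr_gk)^2-|k|^2-c|\F|^2\big),\qquad J=\Div\pi+2\,\E\times\B,\qquad \rho=c\Div\F .
\]
The data set is \emph{admissible} if the following hold.
\begin{enumerate}
\item Outside a compact set, $M$ is diffeomorphic to the complement of a ball in $\R^n$. In this chart $g_{ij}-\delta_{ij}\in C^2_{-q}$ and $k,\F\in C^1_{-1-q}$ for some $q\in(\frac{n-2}2,n-2)$, and $\mu,J,\rho=O(r^{-n-q_0})$ for some $q_0>0$.
\item The \emph{charged dominant energy condition} $\mu\ge(|J|^2+|\rho|^2)^{1/2}$ holds.
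\item On $\partial M$ we have $\theta:=H+\tr_{\partial M}k\le0$, where $H=\Div_{\partial M}\nu$ and $\nu$ is the unit normal pointing into $M$.
\end{enumerate}
\end{definition}

Here $f\in C^j_{-q}$ means $\partial^If=O(r^{-q-|I|})$ for $|I|\le j$, and the coordinate radius $r$ is extended to a positive function on $M$. Let $\omega_{n-1}$ be the area of the unit sphere. The energy, momentum and charge are the following limits of integrals over large coordinate spheres:
\[
E=\frac{\oint (g_{ij,i}-g_{ii,j})\nu^j}{2(n-1)\omega_{n-1}},\qquad P_i=\frac{\oint\pi_{ij}\nu^j}{(n-1)\omega_{n-1}},\qquad Q=\frac{\oint\F\cdot\nu}{(n-2)\omega_{n-1}}.
\]
Multiplying $\F$ by a constant of modulus one preserves admissibility, so we can always arrange that $Q\ge0$.

A \emph{multiplier} is a triple $Y=(N,X,\Lambda)$ of a function, a vector field and a complex function, where $\Lambda$ is real if $n\ge4$. We use the pairing
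\[
\langle Y,(\mu,J,\rho)\rangle=N\mu+J(X)-\re(\overline\Lambda\rho).
\]
The cone $\C=\{N\ge(|X|^2+|\Lambda|^2)^{1/2}\}$ is its own dual for this pairing.

\begin{definition}
Fix $(g,\pi,\F)$. For other data $(g',\pi',\F')$ with densities $(\mu',J',\rho')$, let $b=(g^{-1}g')^{-1/2}$, which is an isometry from $(TM,g)$ to $(TM,g')$. The \emph{modified constraint operator} is
\[
\bP(g',\pi',\F')=(\mu',\,J'\circ b,\,\rho').
\]
\end{definition}

Thus the primed data satisfy the charged dominant energy condition exactly when $\bP$ takes values in the \emph{fixed} cone $\C$. We write $D\bP$ for the linearization at $(g,\pi,\F)$. When $\F=0$, its first two components form the linearized operator of \cite{CH,HL}. The components of the adjoint equation $D\bP^*Y=0$ that are dual to $\pi$ and $\F$ are
\begin{equation}\label{eq:adj}
L_Xg=-2Nk,\qquad \nabla\Lambda=N\F+i\,\F\times X .
\end{equation}
The next lemma is proved in Appendix~\ref{app:kernel}.

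\begin{lemma}\label{lem:kernel}
Let $Y$ be a distributional solution of $D\bP^*Y=0$ on $\Int M$, where the data are admissible. Then $Y$ is smooth up to $\partial M$. If $Y$ takes values in $\C$, then $Y-Y_\infty\in C^1_{-q}$ for a constant $Y_\infty$. If $Y\in C^1_{-q}$, then $Y=0$.
\end{lemma}

Let $\mathbb S$ be the complex spinor bundle, with Hermitian Clifford multiplication $\sigma_i\sigma_j+\sigma_j\sigma_i=2\delta_{ij}$ in an orthonormal frame. For $n=3$ we take $\sigma_1\sigma_2=i\sigma_3$. On $\mathbb S\oplus\mathbb S$ define the anticommuting Hermitian involutions
\[
\Gamma_j=\begin{pmatrix}\sigma_j&0\\0&-\sigma_j\end{pmatrix},\qquad \Gamma_0=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad \Gamma_*=\begin{pmatrix}0&i\\-i&0\end{pmatrix}.
\]
Write $\Gamma(X)=X_j\Gamma_j$, and let $\Gamma_{ij}$ and $\Gamma_{ijl}$ be the antisymmetrized products. Put $F_i=\E_i\Gamma_0+\B_i\Gamma_*$ and
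\[
\hn_i=\nabla_i+A_i,\qquad A_i=\tfrac12k_{ij}\Gamma_j-\tfrac12F_i-\tfrac1{2(n-2)}\Gamma_{ai}F_a,\qquad \widehat D=\Gamma_i\hn_i .
\]
The \emph{square} $Y(\psi)$ of a spinor $\psi$ is the multiplier
\[
N=|\psi|^2,\qquad X_j=\langle\psi,\Gamma_j\psi\rangle,\qquad \Lambda=\langle\psi,\Gamma_0\psi\rangle+i\langle\psi,\Gamma_*\psi\rangle,
\]
where the last term is dropped if $n\ge4$. It takes values in $\C$. For arbitrary data, the vector field $\mathcal U_i=-\re\langle\psi,\Gamma_{ij}\hn_j\psi\rangle$ satisfies
\begin{equation}\label{eq:witten}
\Div\mathcal U=|\hn\psi|^2-|\widehat D\psi|^2+\tfrac12\langle Y(\psi),(\mu,J,\rho)\rangle .
\end{equation}
Appendix~\ref{app:witten} verifies this identity and recalls how it leads to the following known theorem.

\begin{theorem}[\cite{GH,GHHP,BC,Ra}]\label{thm:GH}
Let the data be admissible, and let $\psi_\infty$ be a constant spinor on the end, with square $(N_\infty,X_\infty,\Lambda_\infty)$. There is a spinor $\psi$ with $r^{-1}(\psi-\psi_\infty)\in L^2$ on the end such that
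\[
\int_M|\hn\psi|^2\le\tfrac{(n-1)\omega_{n-1}}2\big(N_\infty E+X_\infty\cdot P-\re(\overline{\Lambda}_\infty Q)\big).
\]
In particular, $E\ge(|P|^2+|Q|^2)^{1/2}$.
\end{theorem}

We will also need a fact about degree.

\begin{lemma}\label{lem:degree}
Let $x:M\to\R^n$ be continuous, smooth on $\Int M$, and constant on each component of $\partial M$. Suppose that its Jacobian is nonnegative and that $dx$ tends to an invertible constant matrix at infinity. Then $x$ is proper and surjective, and it is injective on the subset of $\Int M$ where the Jacobian is positive.
\end{lemma}
\begin{proof}
The map is asymptotic to a linear isomorphism, so it is proper. Its degree is defined over the connected set $\R^n\setminus x(\partial M)$ and equals $1$. The image is therefore dense, and it is closed. If two points of positive Jacobian had the same image, then disjoint neighborhoods of them would cover a common open set. A regular value in that set would show that the degree is at least $2$.
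\end{proof}

\section{The Lagrange multiplier}\label{sec:multiplier}

By Theorem~\ref{thm:GH}, data as in Theorem~\ref{thm:main} minimize the mass-to-charge ratio. The next result therefore applies to them, and it contains the first assertion of Theorem~\ref{thm:min}.

\begin{theorem}\label{thm:mult}
Suppose that an admissible data set locally minimizes the mass-to-charge ratio. Then $E^2=|P|^2+|Q|^2$, and there is a unique multiplier $Y$ with
\begin{equation}\label{eq:Y}
D\bP^*Y=0,\qquad Y-(E,-P,Q)/|Q|\in C^1_{-q}.
\end{equation}
It takes values in $\C$ and satisfies $\langle Y,(\mu,J,\rho)\rangle=0$. On $\partial M$ we have
\begin{equation}\label{eq:bdry}
\Lambda=0,\qquad X=N\nu,\qquad N\theta=0.
\end{equation}
\end{theorem}

\begin{proof}
Let $m=(E^2-|P|^2)^{1/2}$ and $\mathcal R=m/|Q|$. Theorem~\ref{thm:GH} gives $m\ge|Q|>0$. Fix $0<\kappa<\min(q_0,2q+2-n)$, and note that $\kappa<q$. Write $\Phi_0=(\mu,J,\rho)$. We consider smooth variations $u=(h,w,f)$ of $(g,\pi,\F)$ that lie in $C^2_{-q}\times C^1_{-1-q}\times C^1_{-1-q}$ and have $D\bP(u)=O(r^{-n-\kappa})$. Along the line in direction $u$, the quantities $E,P,Q$ are affine in the parameter $t$, and
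\[
\bP=\Phi_0+tD\bP(u)+O(t^2r^{-2-2q}).
\]

\emph{Separation.} In the Banach space $C^0_{-n-\kappa}\times C^0(\partial M)\times\R$, let $\mathcal O$ be the open convex cone of triples whose last two entries are positive and whose first entry lies in $\C+(\varepsilon r^{-n-\kappa},0,0)$ for some $\varepsilon>0$. It is disjoint from the linear subspace
\[
\big\{\big(s\Phi_0+D\bP(u),\ -s\theta-D\theta(u),\ -D\mathcal R(u)\big):\ s\in\R,\ u\text{ as above}\big\}.
\]
Indeed, suppose that $(s,u)$ gives a point of $\mathcal O$. Then
\[
\bP=(1-ts)\Phi_0+t\big(s\Phi_0+D\bP(u)\big)+O(t^2r^{-n-\kappa})
\]
lies in $\C$ for small $t>0$. In the same way $\theta$ becomes negative, and $\mathcal R$ decreases. This contradicts minimality.

By the Hahn--Banach theorem there is a nonzero continuous functional $(\mathcal Y,\mathfrak b,\lambda)$, nonnegative on $\mathcal O$, such that
\begin{equation}\label{eq:HB}
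\mathcal Y\big(s\Phi_0+D\bP(u)\big)=\int_{\partial M}\big(s\theta+D\theta(u)\big)\,d\mathfrak b+\lambda D\mathcal R(u)
\end{equation}
for all $(s,u)$. Here $\lambda\ge0$, and $\mathfrak b$ is a nonnegative measure. On sections that are $o(r^{-n-\kappa})$, the functional $\mathcal Y$ is integration against a $\C$-valued measure. Variations with compact support in $\Int M$ show that this measure solves the adjoint equation there. By Lemma~\ref{lem:kernel}, it has a smooth density $Y$ on $\Int M$, with a limit $Y_\infty$ at infinity.

\emph{The boundary.} Take $u$ with compact support such that $h$ vanishes to second order on $\partial M$, and $w$ and $f$ vanish on $\partial M$. Then $D\theta(u)=0$, integration by parts produces no boundary term, and $D\bP(u)|_{\partial M}$ can be prescribed freely. Hence the measure representing $\mathcal Y$ has no part on $\partial M$.

Now assume only that $h=0$ on $\partial M$, and let $\dot H$ be the variation of $H$. Since $\tr_{\partial M}k=-\pi(\nu,\nu)$, integration by parts turns \eqref{eq:HB} into
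\[
\int_{\partial M}\big(N\dot H-w(X,\nu)+c\re(\overline\Lambda f\cdot\nu)\big)=\int_{\partial M}\big(\dot H-w(\nu,\nu)\big)\,d\mathfrak b .
\]
The quantities $\dot H$, $w$ and $f$ are arbitrary on $\partial M$. So $\mathfrak b$ has density $N$, and $X=N\nu$ and $\Lambda=0$ there. Taking $u=0$ and $s=1$ gives $\int_M\langle Y,\Phi_0\rangle=\int_{\partial M}N\theta$. The first integrand is nonnegative and the second is nonpositive, so both vanish.

\emph{Infinity.} Take $u$ supported in the end and equal, for large $r$, to
\[
h_{ij}=a_1r^{2-n}\delta_{ij},\qquad w_{ij}=V_{i,j}+V_{j,i}-V_{l,l}\delta_{ij},\quad V=a_2r^{2-n},\qquad f=a_3\,\partial r^{2-n},
\]
where $a_1$ and $a_3$ are constants and $a_2$ is a constant vector. These solve the linearized constraints of flat space, so $D\bP(u)=O(r^{-n-q})$. They realize every variation $(\dot E,\dot P,\dot Q)$. After integration by parts, \eqref{eq:HB} reads
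\[
(n-1)\omega_{n-1}\big(N_\infty\dot E+X_\infty\cdot\dot P-\re(\overline\Lambda_\infty\dot Q)\big)=\frac{\lambda}{m|Q|}\Big(E\dot E-P\cdot\dot P-\frac{m^2}{|Q|^2}\re(\overline Q\dot Q)\Big).
\]
Thus $Y_\infty$ is $\lambda$ times a positive multiple of $(E,-P,m^2Q/|Q|^2)$.

Suppose that $\lambda=0$. Then $Y=0$ by Lemma~\ref{lem:kernel}, so $\mathfrak b=0$ and $\mathcal Y$ annihilates all sections that are $o(r^{-n-\kappa})$. The variation $h_{ij}=r^{2-n-\kappa}\delta_{ij}$, cut off to the end, has $D\bP(u)=(Cr^{-n-\kappa},0,0)+o(r^{-n-\kappa})$ with $C\neq0$. So $\mathcal Y$ vanishes at an interior point of a cone on which it is nonnegative. Then $\mathcal Y=0$, a contradiction.

Hence $\lambda>0$. The condition $Y_\infty\in\C$ now says that $m^2\ge m^4/|Q|^2$, so $m=|Q|$. Rescaling $Y$ gives \eqref{eq:Y}, and uniqueness follows from Lemma~\ref{lem:kernel}.
\end{proof}

From now on the data are as in Theorem~\ref{thm:main}, with $Q>0$, and $Y=(N,X,\Lambda)$ is the multiplier just constructed. In particular $\Lambda\to1$ at infinity.

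\begin{corollary}\label{cor:H1}
$H^1(M;\R)=0$.
\end{corollary}
\begin{proof}
Otherwise $M$ has a connected double cover. The cover has two ends, since the end of $M$ is simply connected. Cut off one of them along a large coordinate sphere $\Sigma$. With respect to the normal pointing into the remaining manifold, $\Sigma$ has $\theta<0$. So the remaining manifold is admissible, and it has the same $E,P,Q$. By uniqueness its multiplier is the lift of $Y$. Then \eqref{eq:bdry} gives $\Lambda=0$ on $\Sigma$, although $\Lambda$ is close to $1$ there.
\end{proof}

Let $V_\infty$ be the $+1$ eigenspace of the involution $(Q\Gamma_0-\Gamma(P))/E$. Its dimension is half the rank of $\mathbb S\oplus\mathbb S$.

\begin{proposition}\label{prop:square}
Every $\psi_\infty\in V_\infty$ is the limit at infinity of a spinor $\psi$ with $\hn\psi=0$, and $Y(\psi)=(Q/E)|\psi_\infty|^2\,Y$. In particular, $N>0$ on $M$.
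\end{proposition}
\begin{proof}
The square of $\psi_\infty$ is $|\psi_\infty|^2(E,-P,Q)/E$. So the right side in Theorem~\ref{thm:GH} vanishes, and $\hn\psi=0$. Integrating $\partial\psi=O(r^{-1-q})|\psi|$ along rays gives $\psi-\psi_\infty\in C^1_{-q}$. By \eqref{eq:witten}, $\langle Y(\psi),\Phi_0\rangle=0$.

Let $u$ be a variation with compact support in $\Int M$. Identify the spinor bundles of the varied metrics by the lift of $b$, as in \cite{BG}, and keep $\psi$ fixed. Then $N$ and $\Lambda$ are unchanged and $X$ becomes $bX$. The last term of \eqref{eq:witten} is therefore $\frac12\langle Y(\psi),\bP\rangle$. The field $\mathcal U$ has compact support, and the first two terms on the right are $O(t^2)$. We integrate and differentiate at $t=0$. The variation of the volume form does not contribute, because $\langle Y(\psi),\Phi_0\rangle=0$. We obtain $\int\langle Y(\psi),D\bP(u)\rangle=0$. So $Y(\psi)$ solves the adjoint equation, and Lemma~\ref{lem:kernel} identifies it. Finally, a nonzero parallel spinor has no zeros.
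\end{proof}

The next two sections prove the following statement.

\begin{proposition}\label{prop:static}
The potential $\Lambda$ is real and positive on $\Int M$, and $\partial_\nu\Lambda>0$ on $\partial M$. We have $N^2-|X|^2=\Lambda^2$, and the one-form $\Lambda^{-2}X^\flat$ is closed. There is a map $x:M\to\R^n$ as in Lemma~\ref{lem:degree} such that on $\Int M$
\begin{equation}\label{eq:gamma}
|dx|^2=\gamma:=\Lambda^{\frac2{n-2}}\big(g+\Lambda^{-2}X^\flat\otimes X^\flat\big).
\end{equation}
\end{proposition}

\section{Dimension three}\label{sec:three}

Let $n=3$, and let $\psi=(\alpha,\beta)$ be a parallel spinor with $Y(\psi)=Y$. It satisfies
\begin{equation}\label{eq:ab}
\nabla_i\alpha=-\tfrac12k_{ij}\sigma_j\alpha+\tfrac12\sigma(\F)\sigma_i\beta,\qquad
\nabla_i\beta=\tfrac12k_{ij}\sigma_j\beta+\tfrac12\sigma(\overline\F)\sigma_i\alpha .
\end{equation}
Put $a_j=\alpha^*\sigma_j\alpha$ and $a'_j=\beta^*\sigma_j\beta$. Then $N=|a|+|a'|$, $X=a-a'$ and $\Lambda=2\beta^*\alpha$. From $\alpha\alpha^*=\frac12(|a|+\sigma(a))$ and the same formula for $\beta$ we get
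\[
\eta:=|\Lambda|^2=2(|a||a'|+a\cdot a')=N^2-|X|^2 .
\]
The antisymmetric part of $\sigma_j\sigma_l\sigma_i$ in $i,j$ is $i\epsilon_{ijl}$, so \eqref{eq:ab} gives
\begin{equation}\label{eq:curl}
\curl X=-2\im(\overline\Lambda\F).
\end{equation}

\begin{lemma}\label{lem:x}
There is a smooth map $x:M\to\R^3$ as in Lemma~\ref{lem:degree}, with Jacobian $N\eta$, such that
\begin{equation}\label{eq:dx}
|dx|^2=\eta\,g+X^\flat\otimes X^\flat .
\end{equation}
\end{lemma}
\begin{proof}
Let $(\tilde\alpha,\tilde\beta)$ be any solution of \eqref{eq:ab}, and let $\omega_j=\alpha^*\sigma_j\tilde\alpha+\beta^*\sigma_j\tilde\beta$. Then $\nabla_i\omega_j$ equals
\[
k_{ij}(\beta^*\tilde\beta-\alpha^*\tilde\alpha)+\tfrac12\alpha^*\big(\sigma_i\sigma(\F)\sigma_j+\sigma_j\sigma(\F)\sigma_i\big)\tilde\beta+\tfrac12\beta^*\big(\sigma_i\sigma(\overline\F)\sigma_j+\sigma_j\sigma(\overline\F)\sigma_i\big)\tilde\alpha .
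\]
This is symmetric, so $\omega$ is closed. Let $C$ be the parallel antiunitary map of $\mathbb S$ with $C^2=-1$ and $C\sigma_j=-\sigma_jC$. Then $(C\beta,C\alpha)$ also solves \eqref{eq:ab}. We apply the above to $(\alpha,\beta)$ and to $(C\beta,C\alpha)$. By Corollary~\ref{cor:H1} there are real functions $x^1,x^2,x^3$ with
\[
dx^3=a+a',\qquad dx^1+i\,dx^2=2w,\qquad w_j=\alpha^*\sigma_jC\beta=\beta^*\sigma_jC\alpha .
\]
We have $w_i\overline w_j=\frac14\tr\big(\sigma_i(|a'|-\sigma(a'))\sigma_j(|a|+\sigma(a))\big)$, and hence
\[
4\re(w_i\overline w_j)=\eta\,\delta_{ij}-2(a_ia'_j+a'_ia_j).
\]
Adding $(a+a')_i(a+a')_j$ gives \eqref{eq:dx}.

The Jacobian is a polynomial in the real and imaginary parts of the components of $\psi$, and its square is $(N\eta)^2$. It is therefore $\pm N\eta$ with one fixed sign, which we make positive by reflecting $\R^3$. By \eqref{eq:bdry} and \eqref{eq:dx}, $x$ is constant on each boundary component. At infinity $\psi\to\psi_\infty$ and $\eta\to1$.
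\end{proof}

Let $Z=\{\Lambda=0\}$. By Lemma~\ref{lem:degree}, $x$ is injective on $M\setminus Z$. Near $Z$ we have $X\ne0$. There we put $v=X/|X|$ and $\xi=dx(v)/N$. By \eqref{eq:dx},
\begin{equation}\label{eq:xi}
|\xi|=1,\qquad X^\flat=\tfrac{|X|}N\,\xi\cdot dx .
\end{equation}

\begin{lemma}\label{lem:leaves}
For each $y\in x(Z)$, the set $x^{-1}(y)\cap Z$ is a closed embedded surface orthogonal to $X$. Each of its components lies in $\Int M$ or is a component of $\partial M$.
\end{lemma}
\begin{proof}
Let $p\in Z$, and rotate $\R^3$ so that $\xi(p)=(0,0,1)$. Then $dx^3(v)\ne0$ at $p$. So $\{x^3=x^3(p)\}$ is a smooth disc $\Sigma$ near $p$, and it contains $x^{-1}(x(p))$ near $p$. If $p\in\partial M$, then $\Sigma$ is a piece of $\partial M$. It suffices to show that, for $p\in\Int M$, the map $z=(x^1,x^2)$ is constant on $\Sigma$. Indeed, \eqref{eq:dx} then gives $\Sigma\subset Z$ and $X\perp\Sigma$, and compactness follows from properness.

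Let $\xi'=(\xi^1,\xi^2)$. For $e$ tangent to $\Sigma$, equations \eqref{eq:dx} and \eqref{eq:xi} give
\[
(1-|\xi'|^2)\,|dz(e)|^2\le\eta|e|^2\le|dz(e)|^2 .
\]
Since $\xi'(p)=0$, we can shrink $\Sigma$ so that $dz$ vanishes on $\Sigma\cap Z$ and has singular values with ratio at most $3/2$ elsewhere. The Jacobian of $z$ does not change sign, because that of $x$ does not and $x^3$ is a submersion. Thus $z$ is a smooth $\frac32$-quasiregular map in a suitably oriented isothermal coordinate $\zeta$ centered at $p$.

Suppose that $z$ is not constant. By the Stoilow factorization \cite[Section 5.5]{AIM}, it is a quasiconformal homeomorphism followed by a nonconstant holomorphic function. So $z$ is open and $\Sigma\setminus Z$ is dense in $\Sigma$. As $z$ is injective on this dense open set, the holomorphic factor has no critical point. Hence $z$ is $\frac32$-quasiconformal near $p$, and its inverse is locally H\"older continuous with exponent $\frac23$ \cite[Section 3.10]{AIM}. That is, $|z(\zeta)-z(0)|\ge C^{-1}|\zeta|^{3/2}$. But $z$ is smooth and $dz(p)=0$, so $|z(\zeta)-z(0)|\le C|\zeta|^2$. This is a contradiction.
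\end{proof}

Call the components of these surfaces \emph{leaves}. Near a leaf $L$, the flow of $X/N^2$ gives collar coordinates $(s,p)$ with $p\in L$. Write $y=x(L)$. Then
\begin{equation}\label{eq:collar}
x=y+s\,\xi(p)+O(s^2),\qquad \Lambda=s\dot\Lambda(p)+O(s^2).
\end{equation}
If $e$ is tangent to $L$ and is extended by the flow, then \eqref{eq:xi} and $\xi\cdot d\xi=0$ show that
\begin{equation}\label{eq:Xe}
X^\flat(e)=O(s^2).
\end{equation}

\begin{lemma}\label{lem:dichotomy}
The function $\dot\Lambda$ is constant on $L$. If $\dot\Lambda=0$, then $\xi$ is constant on $L$. If $\dot\Lambda\ne0$, then each thin one-sided open collar of $L$ lies in $M\setminus Z$, and $x$ maps it onto a punctured neighborhood of $y$.
\end{lemma}
\begin{proof}
Let $(e_1,e_2,v)$ be an oriented orthonormal frame. By \eqref{eq:adj},
\[
d\Lambda(e_1-ie_2)=(N-|X|)\,\F\cdot(e_1-ie_2)=O(s^2).
\]
By \eqref{eq:Xe}, the $\partial_s$ components of $e_1$ and $e_2$ are $O(s^2)$. The terms of order $s$ therefore give $(e_1-ie_2)\dot\Lambda=0$ on $L$. This is a Cauchy--Riemann equation on a closed surface, so $\dot\Lambda$ is constant.

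Next, insert \eqref{eq:collar} and \eqref{eq:Xe} into \eqref{eq:dx}. This gives $|d\xi(e)|=|\dot\Lambda||e|$ for $e$ tangent to $L$. If $\dot\Lambda\neq0$, then $\xi:L\to S^2$ is a covering, and hence a diffeomorphism. In polar coordinates about $y$, the map $x$ is $(|s|+O(s^2),\pm\xi+O(s))$ on either side of $L$. This is a diffeomorphism up to $s=0$.
\end{proof}

\begin{lemma}\label{lem:Z}
We have $Z=\partial M$, and $\dot\Lambda\ne0$ on every component of $\partial M$.
\end{lemma}
\begin{proof}
Let $p\in Z$ lie in the closure of $M\setminus Z$, and put $y=x(p)$. Since $x$ is injective on $M\setminus Z$, we have the following.
\begin{itemize}
\item[$(*)$] If $W\subset M\setminus Z$ and $x(W)$ contains a punctured neighborhood of $y$, then $p\in\overline W$.
\end{itemize}
If $x^{-1}(y)$ contained a point outside $Z$, then a small ball about that point would violate $(*)$. So $x^{-1}(y)$ is a finite union of leaves.

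Suppose that $\dot\Lambda=0$ on all of them. By properness and \eqref{eq:collar}, the points of $x(M)$ within distance $\varepsilon$ of $y$ then lie within distance $O(\varepsilon^2)$ of finitely many lines. This contradicts surjectivity. So one of these leaves $L$ has $\dot\Lambda\ne0$. Applying $(*)$ to its thin collars gives $p\in L$. If $L$ were in $\Int M$, then its two sides would contradict injectivity. Hence $p\in L\subset\partial M$.

It follows that $Z\cap\Int M$ is open and closed in $\Int M$, so it is empty. The argument above then applies to every $p\in\partial M$.
\end{proof}

\begin{lemma}\label{lem:phase}
$\Lambda$ is real and positive on $\Int M$, and $\Lambda^{-2}X^\flat$ is closed.
\end{lemma}
\begin{proof}
By Corollary~\ref{cor:H1} and Lemma~\ref{lem:Z}, we can write $\Lambda=|\Lambda|e^{i\vartheta}$ with $\vartheta\to0$ at infinity. By \eqref{eq:collar} and Lemma~\ref{lem:dichotomy}, $\vartheta$ is smooth up to $\partial M$ and is constant on each boundary component. Write $\overline\Lambda\F=\mathsf R+i\mathsf I$. Then \eqref{eq:adj} gives $\frac12\nabla\eta=N\mathsf R-\mathsf I\times X$ and $\eta\nabla\vartheta=N\mathsf I+\mathsf R\times X$. Together with \eqref{eq:curl}, this yields
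\[
T:=-\tfrac12\curl\frac X\eta=\frac{N^2\mathsf I+N\mathsf R\times X-(\mathsf I\cdot X)X}{\eta^2}=\frac N\eta\Big(\nabla\vartheta-\frac{X(\vartheta)}{N^2}X\Big).
\]
So $T$ is divergence free and has zero flux through every closed surface, and $T\cdot\nabla\vartheta\ge|\nabla\vartheta|^2/N$.

We integrate $\Div(\vartheta T)$ over the region between the surfaces $\{s=\varepsilon\}$ and a large coordinate sphere. The outer boundary term is $O(r^{1-2q})$, which tends to zero. Near $\partial M$, equation \eqref{eq:Xe} and $N^2-|X|^2=O(s^2)$ give $\nabla s-N^{-2}X(s)X=O(s^2)$. Hence $T\cdot\nabla s$ is bounded. On each inner surface we may subtract the boundary value from $\vartheta$, so the inner boundary terms are $O(\varepsilon)$. Therefore $\vartheta=0$ and $T=0$.
\end{proof}

Lemmas~\ref{lem:x}, \ref{lem:Z} and~\ref{lem:phase} prove Proposition~\ref{prop:static} for $n=3$.

\section{Higher dimensions}\label{sec:higher}

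Let $n\ge4$. The square of a single spinor no longer satisfies $N^2=|X|^2+\Lambda^2$ for algebraic reasons. We use instead the fact that all the spinors of Proposition~\ref{prop:square} have the same square up to scale. They span a subbundle $V$ of half rank. For each of them with $Y(\psi)=Y$, differentiation gives
\begin{equation}\label{eq:first}
\nabla N=-k(X)+\Lambda\E,\qquad \nabla\Lambda=N\E,\qquad \nabla_iX_j=-Nk_{ij}+\tfrac1{n-2}\E_a\langle\psi,\Gamma_{jai}\Gamma_0\psi\rangle .
\end{equation}
Any product of distinct elements of $\{\Gamma_0,\Gamma_1,\dots,\Gamma_n\}$ is traceless. To see this, conjugate by $\Gamma_*$ if the number of factors is odd, and by one of the factors if it is even.

\begin{lemma}\label{lem:algebra}
We have $\nabla X=-Nk$, $N^2=|X|^2+\Lambda^2$ and $X\wedge\E=0$. The bundle $V$ is the eigenbundle of $\Gamma(X)+\Lambda\Gamma_0$ with eigenvalue $N$.
\end{lemma}
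\begin{proof}
Let $y_0=\Lambda/N$ and $y_j=X_j/N$. By Proposition~\ref{prop:square} and polarization, the compression of $\Gamma_A$ to $V$ is the scalar $y_A$, for $A=0,\dots,n$. So in the splitting $V\oplus V^\perp$,
\[
\Gamma_A=\begin{pmatrix}y_A&G^*\\G&G'\end{pmatrix},\qquad G^*G=1-y_A^2,\qquad G'G=-y_AG .
\]
If $|y_A|<1$, then $G$ is invertible, because $V$ has half rank. So $G'=-y_A$. If $|y_A|=1$, then $V$ is an eigenbundle of $\Gamma_A$, and again $G'=-y_A$. Thus the involution $\tau$ that equals $1$ on $V$ and $-1$ on $V^\perp$ satisfies $\tau\Gamma_A+\Gamma_A\tau=2y_A$.

Let $\Theta$ be a product of four distinct $\Gamma_A$. Since $n\ge4$, there is a fifth one, $\Gamma_e$, and it commutes with $\Theta$. Hence
\[
\tr(\tau\Theta)=\tr(\Gamma_e\tau\Gamma_e\Theta)=2y_e\tr(\Gamma_e\Theta)-\tr(\tau\Theta)=-\tr(\tau\Theta).
\]
So the trace of $\Theta$ over $V$ is zero. Averaging the last equation of \eqref{eq:first} over an orthogonal basis of $V$ gives $\nabla X=-Nk$. By \eqref{eq:first}, $N^2-|X|^2-\Lambda^2$ is then constant, and it vanishes at infinity. So $\sum_Ay_A\Gamma_A$ is a traceless involution whose compression to $V$ is $1$. It must equal $\tau$.

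Finally, let $\psi_l$ be an orthogonal basis of the parallel sections of $V$ with $|\psi_l|^2=N$. Then
\[
\Pi:=\sum_l\psi_l\psi_l^*=\tfrac12\big(N+\Gamma(X)+\Lambda\Gamma_0\big),\qquad \nabla_i\Pi=-A_i\Pi-\Pi A_i^* .
\]
Every term in the second equation lies in the span of $1$ and the $\Gamma_A$, except for a nonzero multiple of $\E_aX_j\Gamma_{aij}\Gamma_0$. Distinct products are orthogonal for the trace, so this term vanishes for each $i$. That means $X\wedge\E=0$.
\end{proof}

In particular, $X^\flat$ is closed and $d\Lambda\wedge X^\flat=0$. The relation $\langle Y,(\mu,J,\rho)\rangle=0$ between two elements of $\C$, with $Y\ne0$, forces
\begin{equation}\label{eq:dust}
(\mu,J,\rho)=\tfrac\mu N\,(N,-X,\Lambda).
\end{equation}
(This holds for $n=3$ as well.) Thus $c\Div(N^{-1}\nabla\Lambda)=(\mu/N)\Lambda$, with $\Lambda=0$ on $\partial M$ and $\Lambda\to1$ at infinity. By the maximum principle and Hopf's lemma, $\Lambda>0$ on $\Int M$ and $\partial_\nu\Lambda>0$ on $\partial M$. So the metric $\gamma$ of \eqref{eq:gamma} is defined on $\Int M$, and $\Lambda^{-2}X^\flat$ is closed.

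\begin{lemma}\label{lem:flat}
The metric $\gamma$ has trivial holonomy.
\end{lemma}
\begin{proof}
Where $X\ne0$, write $X=\Lambda\sinh\zeta\,v$ with $|v|=1$, so that $N=\Lambda\cosh\zeta$ and $\E=\varepsilon v$ for a function $\varepsilon$. Let
\[
B=\exp\big(\tfrac\zeta2\Gamma(v)\big)=\frac{N+\Lambda+\Gamma(X)}{\sqrt{2\Lambda(N+\Lambda)}},
\]
which is smooth on all of $\Int M$. By Lemma~\ref{lem:algebra}, the sections of $V$ are the spinors $\psi=\Lambda^{1/2}B\chi$ with $\Gamma_0\chi=\chi$. The bundle $\{\Gamma_0=1\}$ is a copy of $\mathbb S$.

We project the equation $\Lambda^{-1/2}B^{-1}\hn_e\psi=0$ to this bundle. Let $\perp$ denote the component orthogonal to $v$. Besides $\nabla_e\chi$, we get the following terms acting on $\chi$.
\begin{itemize}
\item The derivative of $B$ contributes $-\frac12(\cosh\zeta-1)\Gamma(v)\Gamma(\nabla_ev)$.
\item The tensor $k$ contributes $-\frac12\sinh\zeta\,\Gamma(v)\Gamma(k(e)^\perp)$.
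\item The field $\E$ contributes $-\frac12\varepsilon\cosh\zeta\,\langle v,e\rangle-\frac\varepsilon{2(n-2)}\Gamma(v)\Gamma(e^\perp)$.
\item The factor $\Lambda^{1/2}$ contributes $\frac12\varepsilon\cosh\zeta\,\langle v,e\rangle$.
\end{itemize}
The equation $\nabla X=-Nk$ gives $k(e)^\perp=-\tanh\zeta\,\nabla_ev$. Hence
\begin{equation}\label{eq:chi}
\nabla_e\chi+\tfrac12\Gamma(v)\,\Gamma\Big((1-\sech\zeta)\nabla_ev-\tfrac{\varepsilon}{n-2}e^\perp\Big)\chi=0 .
\end{equation}
This is the spin lift of the metric connection $\nabla'$ that agrees with $\nabla$ in its components within $v^\perp$ and has
\[
\nabla'_ev=\sech\zeta\,\nabla_ev+\tfrac\varepsilon{n-2}e^\perp .
\]

We claim that $\nabla'$ is the Levi-Civita connection of $\gamma$, under the symmetric isometry from $(TM,g)$ to $(TM,\gamma)$. Locally $X^\flat=dh$, the potential $\Lambda$ is a function of $h$, and $g=a^2dh^2+g_h$ with $a=(\Lambda\sinh\zeta)^{-1}$. Adding $\Lambda^{-2}dh^2$ replaces $a$ by $\bar a=a\cosh\zeta=\Lambda^{-1}\coth\zeta$. This multiplies the second fundamental form of the level sets by $\sech\zeta$. Along the level sets we also have $d\bar a=\sech\zeta\,da$. So $\nabla v$ is multiplied by $\sech\zeta$, and the other connection forms are unchanged. The conformal factor then adds $\frac1{n-2}\sech\zeta\,v(\log\Lambda)\,e^\perp=\frac\varepsilon{n-2}e^\perp$. This proves the claim.

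On the interior of $\{X=0\}$ we have $B=1$ and $\E=\nabla\log\Lambda$. There the projected equation is $\nabla_i\chi=\frac1{2(n-2)}\E_a\Gamma_{ai}\chi$, which again says that $\chi$ is parallel for $\gamma$. By density the spinors $\chi$ are parallel for $\gamma$ on all of $\Int M$. They span the spinor bundle, so the holonomy is trivial.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:static} for $n\ge4$]
By Lemma~\ref{lem:flat} and Corollary~\ref{cor:H1}, $\gamma$ has an oriented parallel orthonormal coframe of the form $dx^1,\dots,dx^n$. The Christoffel symbols of $\gamma$ are $O(r^{-1-q})$, so this coframe has a constant limit at infinity. Let $s$ be the $g$-distance to $\partial M$. Near $\partial M$ the potential $\Lambda$ is comparable to $s$, and $X^\flat=N\,ds+O(s)$. Therefore $|\partial_sx|\le Cs^{\frac1{n-2}-1}$, and the tangential derivatives of $x$ are $O(s^{\frac1{n-2}})$. So $x$ extends continuously to $\partial M$ and is constant on each component. The other assertions were proved above.
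\end{proof}

\section{Main argument}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $x$ be the map of Proposition~\ref{prop:static}, and let $p_j$ be the image of the $j$th boundary component. By Lemma~\ref{lem:degree}, $x$ is proper and surjective, and it is an injective local diffeomorphism on $\Int M$. No interior point is mapped to $p_j$, since points near the $j$th component would then violate injectivity. So $x$ is a diffeomorphism from $\Int M$ to $\R^n\setminus\{p_1,\dots,p_\ell\}$. The $p_j$ are distinct because a punctured ball is connected. The boundary is marginally trapped because $N>0$ and $N\theta=0$.

Put $U=1/\Lambda$. By Corollary~\ref{cor:H1}, $\Lambda^{-2}X^\flat=d\varphi$ for a function $\varphi$ on $\Int M$. On $\R\times\Int M$, with first coordinate $u$, consider the Killing development
\[
\mathbf g=-(N^2-|X|^2)\,du^2+2X^\flat du+g=-\Lambda^2(du-d\varphi)^2+\Lambda^{-\frac2{n-2}}\gamma .
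\]
With $t=u-\varphi$, this is the metric \eqref{eq:MP}. The slice $\{u=0\}$ is the graph $t=-\varphi$. It has induced metric $g$ and future unit normal $\mathbf n=(\partial_u-X)/N$. Its second fundamental form is $-L_Xg/(2N)$, which equals $k$ by \eqref{eq:adj}.

Since $\Lambda$ is real, solving \eqref{eq:adj} for $\F$ gives
\[
\E=\frac N{\Lambda^2}\Big(\nabla\Lambda-\frac{X(\Lambda)}{N^2}X\Big),\qquad \B=\frac{X\times\nabla\Lambda}{\Lambda^2}.
\]
For $n\ge4$ we use here that $\nabla\Lambda\wedge X=0$, so that the first expression is $\nabla\Lambda/N$. These are the electric field $\mathbf F(\cdot,\mathbf n)$ and the magnetic field that $\mathbf F=d\Lambda\wedge dt$ induces on the slice.

The metric $\bar g=g+\Lambda^{-2}X^\flat\otimes X^\flat=U^{\frac2{n-2}}|dx|^2$ has inverse $g^{-1}-N^{-2}X\otimes X$ and volume form $(N/\Lambda)\,dV_g$. Hence the flux form of $\E$ with respect to $g$ equals the Euclidean flux form of $-\nabla U$. By \eqref{eq:dust},
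\[
-\Delta U\,dx=\Div\E\,dV_g=\frac{\mu\Lambda}{cN}\,dV_g
\]
away from the $p_j$. This defines $S\ge0$, and \eqref{eq:dust} shows that $S$, $\mu$ and $\rho$ have the same zeros. A positive superharmonic function on a punctured ball extends superharmonically across the puncture, with a point mass equal to the limiting flux. At $p_j$ this flux is the integral of $\E\cdot\nu=\partial_\nu\Lambda/N$ over the $j$th boundary component, and it is positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:min} and Corollary~\ref{cor:main}]
Theorem~\ref{thm:min} follows from Theorem~\ref{thm:mult} and Theorem~\ref{thm:main}. If $\rho=0$, then $\mu$, $J$ and $S$ vanish by \eqref{eq:dust}. In that case $U-1-\sum_jm_j|x-p_j|^{2-n}$ is harmonic on $\R^n$ and tends to zero at infinity.
\end{proof}

\appendix

\section{The kernel of the adjoint operator}\label{app:kernel}

The argument is that of \cite[Proposition 2.1]{BeC} and \cite[Appendices B and C]{HL}.

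\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
The component of $D\bP^*Y=0$ that is dual to $g$ expresses $\nabla^2N-(\Delta N)g$ linearly in terms of $Y$ and $\nabla Y$. Differentiating \eqref{eq:adj} and commuting derivatives does the same for $\nabla^2X$ and $\nabla^2\Lambda$. The coefficients of $\nabla Y$ are linear in $k$ and $\F$. The coefficients of $Y$ are linear in the curvature, $\nabla k$ and $\nabla\F$, or quadratic in $k$ and $\F$.

The trace of this system is elliptic, so $Y$ is smooth in the interior. Along any curve the system is a linear ordinary differential equation for $(Y,\nabla Y)$. So $Y$ is smooth up to $\partial M$, and it vanishes identically if it vanishes on an open set. On the end,
\begin{equation}\label{eq:hess}
|\partial^2Y|\le Cr^{-1-q}|\partial Y|+Cr^{-2-q}|Y| .
\end{equation}
Gr\"onwall's inequality along rays shows that $\partial Y$ is bounded. Then $\partial^2Y=O(r^{-1-q})$, and so $\partial Y$ tends to a constant at the rate $O(r^{-q})$. If $Y$ takes values in $\C$, then the linear part of $N$ is nonnegative and hence zero. The cone inequality then removes the linear parts of $X$ and $\Lambda$.

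If $\partial Y=O(r^{-a})$ with $0<a<1$, then \eqref{eq:hess} improves this to $O(r^{-a-q})$. After finitely many steps $Y$ is bounded. Then $\partial Y=O(r^{-1-q})$ and $Y=Y_\infty+O(r^{-q})$.

Finally, suppose that $Y\in C^1_{-q}$, and let $I(R)=\sup_{r\ge R}r^q(|Y|+r|\partial Y|)$. Integrating \eqref{eq:hess} twice from infinity gives $I(R)\le CR^{-q}I(R)$. So $Y$ vanishes for large $r$, and therefore everywhere.
\end{proof}

\section{The Witten identity}\label{app:witten}

Summing over $j$, we have $\Gamma_{ij}\Gamma_{aj}=-(n-1)\delta_{ia}-(n-2)\Gamma_{ia}$. It follows that
\[
C_i:=-\Gamma_{ij}A_j=\tfrac12\big(\pi_{ij}\Gamma_j-cF_i\big),
\]
which is Hermitian. The Hermitian part of $A_i^*C_i$ is
\[
\tfrac14\big(|k|^2-(\tr_gk)^2+c|\F|^2\big)-\Gamma(\E\times\B).
\]
The last term occurs for $n=3$ and comes from $\Gamma_{ai}\Gamma_0\Gamma_*=\epsilon_{ail}\Gamma_l$. We also have
\[
|\hn\psi|^2-|\widehat D\psi|^2=-\langle\hn_i\psi,\Gamma_{ij}\hn_j\psi\rangle,\qquad \Gamma_{ij}\nabla_i\nabla_j=-\tfrac14R_g .
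\]
Therefore
\[
\Div\mathcal U=|\hn\psi|^2-|\widehat D\psi|^2+\tfrac14R_g|\psi|^2+\langle\psi,(\nabla_iC_i)\psi\rangle-\re\langle\psi,A_i^*C_i\psi\rangle ,
\]
and this is \eqref{eq:witten}.

Suppose that $\Gamma(\nu)\psi=\psi$ on $\partial M$. Then the square of $\psi$ has $X=N\nu$ and $\Lambda=0$ there. Differentiating the boundary condition tangentially gives $\mathcal U\cdot\nu=-\frac12N\theta\ge0$. If $\psi$ is asymptotic to $\psi_\infty$, then the flux of $\mathcal U$ at infinity is the right side of the inequality in Theorem~\ref{thm:GH}. That inequality thus follows from \eqref{eq:witten} once $\widehat D\psi=0$ is solved with these boundary conditions. For $n=3$ this is done in \cite[Section 11]{BC}. For $n\ge4$ we have
\[
\widehat D=\Gamma_i\nabla_i+\tfrac12\tr_gk+\tfrac1{2(n-2)}\Gamma(\E)\Gamma_0 .
\]
The operator $\Gamma_0\widehat D$ is formally self-adjoint with this boundary condition, and it is coercive by \eqref{eq:witten}. The general existence theory of \cite{BC} then applies; see also \cite{Ra}.

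\end{document}
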